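# A Trotter-type dual for two-type annihilating random walks and their scaling limit in dimensions four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bramson and Lebowitz [*J. Stat. Phys.* **62** (1991) 297–372] showed that for annihilating random walks of two types on $\mathbb Z^d$, $d\ge4$, with equal initial densities, the particle density is of order $1/t$. They later found the scaling limit for $d\le3$ and left the dimensions $d\ge4$ to future work. We settle these dimensions. For $d\ge5$, the density is asymptotic to $1/(\gamma t)$, where $\gamma$ is the escape probability of simple random walk, and the two types form asymptotically independent Poisson fields. For $d=4$, the limit is a random solution of a reaction–diffusion system started from white noise, and the asymptotic constant is strictly larger than $1/\gamma$.

The main tool is a dual process with values in the unit circle. We obtain it from the Trotter scheme that Klenke and Oeler [*Ann. Probab.* **38** (2010) 479–497] used for infinite rate mutually catalytic branching, with the harmonic measure of the disc in place of that of the quadrant.

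## 1. Introduction and main results

### 1.1. Background and motivation

In [6], Bramson and Lebowitz analyzed a lattice model for the reaction $A+B\to\emptyset$. Particles of two types perform independent simple random walks on $\mathbb Z^d$, and two particles of opposite types disappear when they meet. If the types start as independent Poisson fields of the same intensity, then the density at time $t$ is of order $t^{-d/4}$ for $d\le4$ and of order $t^{-1}$ for $d\ge4$. The first rate reflects the initial excess of one type in a box of side $\sqrt t$. The second is the rate given by the law of mass action.

For $d\le3$, the scaling limit was obtained in [8]: the types segregate, and their signed density is the heat flow of white noise. In [7, 8], Bramson and Lebowitz also describe the picture for higher dimensions. For $d>4$, both types should be present locally with the same deterministic concentration. For $d=4$, where the two mechanisms have the same strength, both should be present with varying concentrations. The analysis of these cases is deferred in [8] to a later paper. To our knowledge, no proof has appeared, and even the convergence of $t$ times the density has remained open. More recent work has concentrated on unequal jump rates [9, 14] and on the case where one type does not move [4].

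For systems with one type, exact asymptotics are known [1, 5], and they rest on duality with the voter model. For two types, no tractable dual has been available, as pointed out in [10, 14]. We construct one and use it to prove the picture just described.

The construction follows an idea of Klenke and Oeler [15]. They obtain infinite rate mutually catalytic branching by alternating two steps: a short stretch of heat flow, and an independent resampling of every coordinate from the harmonic measure of the quadrant. The scheme is tractable because resampling does not change the expectation of a harmonic test function. Now let $Q_z$ be the harmonic measure of the unit disc. Then
$$\int y^i\,\bar y^{\,j}\,Q_z(dy)=z^{i-j}\qquad\text{for }i\ge j\ge0 .$$
If $y^i\bar y^j$ stands for $i$ particles of type $A$ and $j$ particles of type $B$, this says that resampling removes all pairs of opposite types. On the same test functions, heat flow corresponds to free motion of the particles. The scheme of [15], run in the disc, is therefore dual to annihilating random walks.

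We use the dual in two ways. An almost harmonic test function shows that sparse Poisson fields remain approximately Poisson, with intensities that obey the rate equations. A Laplace transform estimate shows that the particle field is locally no thinner than a Poisson field of intensity $c_0/t$. This lower bound forces the rate equations to forget everything about early times except the signed density.

Several ingredients come from elsewhere. The description of the model by rate equations with random initial data is familiar in physics; see Lee and Cardy [17]. Two-particle correctors of the kind used in Section 3.4 are standard in kinetic limits [12, 18], and the escape probability enters as it does for coalescing walks [2]. Interacting diffusions with isotropic noise in a convex domain, which are finite rate relatives of our dual, were considered in [13].

### 1.2. The annihilating system

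Let $S=\mathbb Z^d$ and $\langle f,h\rangle=\sum_{k\in S}f(k)h(k)$. Put
$$\mathcal Af(k)=\frac1{2d}\sum_{l\sim k}\bigl(f(l)-f(k)\bigr),\qquad \mathcal S_tf=e^{t\mathcal A}f=p_t*f .$$
With $\nabla$ denoting any nearest neighbor difference, we have the standard bounds (see [16], Chapter 2)
$$p_t(k)\le \frac{C}{(1+t)^{d/2}},\qquad \|\nabla p_t\|_1\le \frac C{(1+t)^{1/2}},\qquad \|\nabla p_t\|_2^2\le \frac C{(1+t)^{d/2+1}}. \tag{1.1}$$
For $d\ge3$, let $\gamma$ be the probability that simple random walk never returns to its starting point. Thus $\int_0^\infty p_t(0)\,dt=1/\gamma$.

A configuration is an element $\xi\in\mathbb Z^S$, with $\xi^+(k)$ particles of type $A$ and $\xi^-(k)$ particles of type $B$ at site $k$. Let $\mathbb L$ be the set of configurations of at most polynomial growth. Every particle jumps at rate 1.

We use the construction of [9], Section 2. Each potential particle carries its own trajectory and a random mark. A particle that jumps onto a site occupied by the other type annihilates with the particle of highest mark there. If the same trajectories and marks are used, then $\xi_0\le\xi_0'$ implies $\xi_t\le\xi'_t$ ([9], Lemma 3).

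For finite configurations, $\sum_k\xi_t(k)$ is constant and $\mathbf E[\xi_t]=\mathcal S_t\xi_0$. Comparing two such configurations with their pointwise minimum and maximum gives
$$\|\xi_t-\xi_t'\|_1\le\|\xi_0-\xi_0'\|_1,\qquad \mathbf E\bigl[|\xi_t-\xi'_t|\bigr]\le\mathcal S_t|\xi_0-\xi_0'|. \tag{1.2}$$
By the second inequality, the process started from $\xi_0\in\mathbb L$ is, at each site, the $L^1$-limit of the processes started from the restrictions of $\xi_0$ to large boxes. That inequality therefore holds on all of $\mathbb L$.

For polynomially bounded $a,b:S\to[0,\infty)$, let $\mathrm{Poi}(a,b)$ be the law of the difference of two independent Poisson fields with intensities $a$ and $b$. Unless another initial state is specified, $\xi_0$ has law $\mathrm{Poi}(\lambda,\lambda)$ for a fixed $\lambda>0$. The density
$$\rho(t):=\mathbf E[|\xi_t(0)|]$$
is nonincreasing and at most $2\lambda$. We need one result from [6].

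**Theorem 0.** *For $d\ge4$, there is a constant $C=C(d,\lambda)$ such that $\rho(t)\le C/t$ for all $t>0$.*

### 1.3. The main results

Let $\mathbb D$ be the closed unit disc and $\mathbb T$ the unit circle. For $z\in\mathbb D$, let $Q_z$ be the law of the first point of $\mathbb T$ visited by planar Brownian motion started at $z$. For $z\in\mathbb D^S$, put $\mathbf Q(z,\cdot)=\bigotimes_kQ_{z(k)}$.

Given $\varepsilon>0$ and $z\in\mathbb D^S$, define a process $Z^\varepsilon$ by $Z^\varepsilon_{0-}=z$ and the following rules, for $j\in\mathbb N_0$.

(i) Given the past, $Z^\varepsilon_{j\varepsilon}$ has law $\mathbf Q(Z^\varepsilon_{j\varepsilon-},\cdot)$.

(ii) For $t\in[j\varepsilon,(j+1)\varepsilon)$, we set $Z^\varepsilon_t=\mathcal S_{t-j\varepsilon}Z^\varepsilon_{j\varepsilon}$.

Write $z^{[n]}=z^n$ for $n\ge0$ and $z^{[n]}=\bar z^{\,-n}$ for $n<0$. Let $\mathbb M$ be the set of $z\in\mathbb D^S$ for which $1-z(k)$ decays faster than every power of $|k|$. The duality function
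$$H(z,\xi):=\prod_{k\in S}z(k)^{[\xi(k)]}$$
is defined if $\xi$ is finite, and also if $z\in\mathbb M$ and $\xi\in\mathbb L$.

**Theorem 1.** *For every $d\ge1$, there is a Feller process $Z$ on $\mathbb T^S$ with the following properties.*

(a) *For $z\in\mathbb D^S$, the process $Z^\varepsilon$ converges in law in $D([0,\infty);\mathbb D^S)$, as $\varepsilon\to0$, to $Z$ with initial law $\mathbf Q(z,\cdot)$.*

(b) *Write $\mathbf E_z$ for the expectation under this initial law. If $z\in\mathbb M$, then $Z_t\in\mathbb M$ almost surely, and*
$$\mathbf E_\xi[H(z,\xi_t)]=\mathbf E_z[H(Z_t,\xi)]\qquad\text{for all }\xi\in\mathbb L,\ t\ge0. \tag{1.3}$$

Next we describe the scaling limit. Let $d\ge4$, and let $P_t$ be the semigroup on $\mathbb R^d$ generated by $\frac1{2d}\Delta$. If $d=4$, let $W$ be white noise with $\mathbf E[W(f)^2]=2\lambda\int f^2$. If $d\ge5$, let $W=0$. Put $w_t=P_tW$. Then $\mathbf E[w_t(x)^2]=\sigma^2/t^2$, where $\sigma^2=2\lambda/\pi^2$ for $d=4$ and $\sigma=0$ for $d\ge5$.

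The rate equations are
$$\partial_ta=\tfrac1{2d}\Delta a-2\gamma ab,\qquad\partial_tb=\tfrac1{2d}\Delta b-2\gamma ab. \tag{1.4}$$
We look for a solution with $a-b=w$. For $s=a+b$, the equations then take the mild form
$$s_t=P_{t-r}s_r-\gamma\int_r^tP_{t-v}(s_v^2-w_v^2)\,dv,\qquad 0<r<t. \tag{1.5}$$

**Proposition 1.1.** *Up to modification, there is exactly one jointly measurable random field $(s_t(x))_{t>0,\,x\in\mathbb R^d}$ that satisfies (1.5) and*
$$s_t\ge|w_t|\vee\frac1{\gamma t},\qquad\sup_{t,x}\,t^2\,\mathbf E[s_t(x)^2]<\infty. \tag{1.6}$$
*It is a function of $W$ and is stationary in $x$.*

For this field, set $a=(s+w)/2$ and $b=(s-w)/2$. We observe the particles on the diffusive scale and on the scale of their mutual distances:
$$\mu_t^\pm:=t^{1-d/2}\sum_k\xi_t^\pm(k)\,\delta_{k/\sqrt t},\qquad\nu_t^\pm:=\sum_k\xi^\pm_t(k)\,\delta_{k/t^{1/d}}.$$

**Theorem 2.** *Let $d\ge4$ and $\lambda>0$. As $t\to\infty$, the following hold.*

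(a) *$t\rho(t)\to\alpha(\lambda):=\mathbf E[s_1(0)]$.*

(b) *In law with respect to the vague topology,*
$$(\mu_t^+,\mu_t^-,\nu_t^+,\nu_t^-)\Longrightarrow\bigl(a_1(x)\,dx,\ b_1(x)\,dx,\ \nu^+,\ \nu^-\bigr).$$
*Here, given $W$, the limits $\nu^+$ and $\nu^-$ are independent homogeneous Poisson processes on $\mathbb R^d$ with intensities $a_1(0)$ and $b_1(0)$.*

For $d\ge5$, the solution is $s_t=1/(\gamma t)$. Hence $\rho(t)\sim1/(\gamma t)$ whatever the initial intensity, and both limiting intensities equal $1/(2\gamma)$. Dimension four behaves differently.

**Corollary 1.2.** *Let $d=4$. The intensities $a_1(0)$ and $b_1(0)$ are almost surely positive, and their difference is centered normal with variance $\sigma^2$. The function $\alpha$ is concave and strictly increasing, and*
$$\frac1\gamma<\mathbf E\Bigl[|w_1(0)|\vee\frac1\gamma\Bigr]\le\alpha(\lambda)\le\frac{1+\sqrt{1+4\gamma^2\sigma^2}}{2\gamma}. \tag{1.7}$$

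*Proof.* The field $a$ solves a linear heat equation with killing rate $2\gamma b$. Also $a_{1/2}\ge w_{1/2}^+$, which is almost surely positive on some open set. The Feynman–Kac formula (see Lemma 4.1) gives $a_1(0)>0$, and likewise $b_1(0)>0$.

The lower bounds in (1.7) follow from (1.6). For $\theta>0$, the field $\theta w_{\theta t}(\sqrt\theta x)$ has the same law as $w$. By uniqueness, $s$ scales in the same way. Thus $\mathbf E[s_t(x)]=\alpha/t$ and $\mathbf E[s_t(x)^2]=\alpha_2/t^2$ with $\alpha_2\ge\alpha^2$. Taking expectations in (1.5) gives $\alpha=\gamma(\alpha_2-\sigma^2)\ge\gamma(\alpha^2-\sigma^2)$, which is the upper bound.

Finally, let $z_\theta$ equal $e^{i\theta}$ at the origin and $1$ elsewhere, and put $X(z)=\sum_k\operatorname{Re}(1-z(k))$. Fejér's identity $|n|=\int_{-\pi}^\pi\frac{1-\cos n\theta}{1-\cos\theta}\frac{d\theta}{2\pi}$ and the duality (1.3) yield
$$\rho(t)=\int_{-\pi}^{\pi}\frac{\mathbf E_{z_\theta}\bigl[1-e^{-2\lambda X(Z_t)}\bigr]}{1-\cos\theta}\,\frac{d\theta}{2\pi}.$$
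So $\rho(t)$, and hence $\alpha$, is concave and nondecreasing in $\lambda$. As $\alpha$ is unbounded by (1.7), it is strictly increasing. ∎

The duality needs the two types to have the same jump rate. We make no claim about unequal rates.

### 1.4. Outline

Section 2 contains the properties of the harmonic measure that we need. In Section 3, we prove Theorem 1 and derive the two estimates that come from the dual. Section 4 treats the rate equations and proves Proposition 1.1. These results are combined in Section 5 to give Theorem 2.

## 2. The harmonic measure $Q$

### 2.1. Harmonic measure and duality

The function $z\mapsto z^{[i-j]}$ is harmonic and agrees with $z^i\bar z^j$ on $\mathbb T$. Therefore
$$\int y^i\bar y^{\,j}\,Q_z(dy)=z^{[i-j]},\qquad i,j\in\mathbb N_0. \tag{2.1}$$
In particular, $Q_z$ has mean $z$, and
$$\int|y-z|^2\,Q_z(dy)=1-|z|^2,\qquad\int\bigl(\operatorname{Re}(y-z)\bigr)^2Q_z(dy)=\tfrac12(1-|z|^2). \tag{2.2}$$
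From now on we write $m=1-z$. On $\mathbb D$ we have
$$|m|^2=2\operatorname{Re}m-(1-|z|^2)\le2\operatorname{Re}m. \tag{2.3}$$
It follows that $\int|1-y|\,Q_z(dy)\le(2\operatorname{Re}m)^{1/2}$. Thus $\mathbf Q(z,\mathbb M)=1$ for $z\in\mathbb M$.

**Lemma 2.1.** *Let the particles of $\xi$ move without interaction for a time $u$, and let $\zeta^A,\zeta^B$ be the resulting occupation numbers of the two types. Let $y\in\mathbb T^S$. If $\xi$ is finite, or if $\xi\in\mathbb L$ and $y\in\mathbb M$, then*
$$\mathbf E[H(y,\zeta^A-\zeta^B)]=H(\mathcal S_uy,\xi)=\int H(y',\xi)\,\mathbf Q(\mathcal S_uy,dy').$$

*Proof.* Since $y$ takes values in $\mathbb T$, we have $H(y,\zeta^A-\zeta^B)=\prod_ky(k)^{\zeta^A(k)}\bar y(k)^{\zeta^B(k)}$. This is a product of independent factors, one for each particle. A particle starting at $k$ contributes a factor with mean $\mathcal S_uy(k)$ or its conjugate, according to its type. This gives the first equality, and the second is (2.1). Infinite products are handled by dominated convergence. ∎

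For $z\in\mathbb M$ and polynomially bounded $a,b\ge0$, define
$$G(z;a,b):=\exp\bigl(-\langle a,m\rangle-\langle b,\bar m\rangle\bigr).$$
If $y\in\mathbb M\cap\mathbb T^S$ and $\xi$ has law $\mathrm{Poi}(a,b)$, then $\mathbf E[H(y,\xi)]=G(y;a,b)$.

All factors in $H$ and $G$ have modulus at most one, and $|1-m-e^{-m}|\le|m|^2/2$ when $\operatorname{Re}m\ge0$. Comparing the products factor by factor, we get
$$|H(z,\xi)-H(z,\xi')|\le\langle|m|,|\xi-\xi'|\rangle, \tag{2.4}$$
$$|G(z;a,b)-G(z;a',b')|\le\langle|m|,|a-a'|+|b-b'|\rangle, \tag{2.5}$$
$$|H(z,\xi)-G(z;\xi^+,\xi^-)|\le\tfrac12\langle|m|^2,|\xi|\rangle. \tag{2.6}$$

### 2.2. Second order estimates

For $z\in\mathbb M$, put
$$X(z):=\sum_k\operatorname{Re}m(k),\qquad\Gamma(z):=\sum_k\bigl(1-|z(k)|^2\bigr).$$
By (2.3), $\|m\|_2^2+\Gamma(z)=2X(z)$. Let $\partial_k$ and $\bar\partial_k$ be the Wirtinger derivatives with respect to $m(k)$.

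**Lemma 2.2.** *Let $z\in\mathbb M$.*

(i) *We have $X(\mathcal S_uz)=X(z)$. If $z\in\mathbb T^S$, then $\Gamma(\mathcal S_uz)\le8uX(z)$.*

(ii) *For $\theta\in[0,1/2]$,*
$$\int e^{-\theta X(y)}\,\mathbf Q(z,dy)\le\exp\bigl(-\theta X(z)+\tfrac12\theta^2\Gamma(z)\bigr).$$

(iii) *Let $F:\mathbb M\to\mathbb C$ be bounded, continuous for the $\ell^1$-distance and smooth in each coordinate. Suppose that $|\partial_k\bar\partial_kF|\le B$ for all $k$. Then*
$$\Bigl|\int F(y)\,\mathbf Q(z,dy)-F(z)\Bigr|\le B\,\Gamma(z).$$

*Proof.* (i) The first claim is clear. The spectrum of $\mathcal A$ on $\ell^2$ lies in $[-2,0]$. So for $z\in\mathbb T^S$,
$$\Gamma(\mathcal S_uz)=\|m\|_2^2-\|\mathcal S_um\|_2^2\le4u\|m\|_2^2=8uX(z).$$

(ii) In each coordinate, apply $e^x\le1+x+x^2$, valid for $|x|\le1$, to $x=\theta\operatorname{Re}(y(k)-z(k))$. Then use (2.2).

(iii) Planar Brownian motion has generator $2\partial\bar\partial$, and its mean exit time from the disc is $(1-|z(k)|^2)/2$. By Dynkin's formula, resampling coordinate $k$ alone changes the expectation of $F$ by at most $B(1-|z(k)|^2)$. Resample the coordinates one after another. The intermediate states converge in $\ell^1$ to a sample from $\mathbf Q(z,\cdot)$, so the errors add up to at most $B\Gamma(z)$. ∎

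## 3. The approximating process $Z^\varepsilon$

### 3.1. Moments

**Lemma 3.1.** *Let $z\in\mathbb M$, $\varepsilon\le1$ and $t\ge0$. Then*
$$\mathbf E_z[|1-Z_t^\varepsilon(k)|]\le\bigl(2\,\mathcal S_t(\operatorname{Re}m)(k)\bigr)^{1/2}, \tag{3.1}$$
$$\mathbf E_z[X(Z^\varepsilon_t)]=X(z),\qquad\mathbf E_z[\Gamma(Z^\varepsilon_t)]\le8\varepsilon X(z). \tag{3.2}$$
*For $t>0$, (3.2) also holds with $Z^\varepsilon_{t-}$ in place of $Z^\varepsilon_t$. If $d\ge3$, $T\ge1$, $R\ge1$ and $\|m\|_1\le R$, then*
$$\mathbf E_z\bigl[\|\mathcal S_T(1-Z^\varepsilon_t)\|_2^2\bigr]\le C\bigl(R^2(T+t)^{-d/2}+R\,T^{1-d/2}\bigr). \tag{3.3}$$

*Proof.* Resampling preserves means, so $\mathbf E_z[Z_t^\varepsilon]=\mathcal S_tz$. Together with (2.3) and Lemma 2.2(i), this gives (3.1) and (3.2).

Let $D_j=Z^\varepsilon_{j\varepsilon}-Z^\varepsilon_{j\varepsilon-}$. Then
$$1-Z_t^\varepsilon=\mathcal S_tm-\sum_{j\varepsilon\le t}\mathcal S_{t-j\varepsilon}D_j .$$
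The variables $D_j(k)$ are centered and orthogonal. Hence, by (2.2), the left side of (3.3) equals
$$\|\mathcal S_{T+t}m\|_2^2+\sum_{j\varepsilon\le t}p_{2(T+t-j\varepsilon)}(0)\,\mathbf E_z[\Gamma(Z^\varepsilon_{j\varepsilon-})].$$
The first term is at most $R^2p_{2(T+t)}(0)$. The expectations are at most $2R$ for $j=0$ and at most $8\varepsilon R$ for $j\ge1$. Now (1.1) gives (3.3). ∎

### 3.2. Convergence and duality

*Proof of Theorem 1.* For $\phi\in C(\mathbb T^S)$, let $K_\varepsilon\phi(y)=\int\phi\,d\mathbf Q(\mathcal S_\varepsilon y,\cdot)$. Let $(\xi_j^\varepsilon)_{j\ge0}$ be the Markov chain on finite configurations whose step consists of free motion for a time $\varepsilon$, followed by the removal of all opposite pairs at each site. Iterating Lemma 2.1, we obtain
$$K_\varepsilon^jH(\cdot,\xi)=\mathbf E_\xi[H(\cdot,\xi_j^\varepsilon)].$$

Suppose that $\xi$ has at most $N$ particles. One step of the chain agrees with the true process run for a time $\varepsilon$, unless at least two jumps occur. This has probability at most $N^2\varepsilon^2$. Therefore
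$$K_\varepsilon^{\lfloor t/\varepsilon\rfloor}H(\cdot,\xi)\longrightarrow\mathbf E_\xi[H(\cdot,\xi_t)]\quad\text{uniformly on }\mathbb T^S.$$

The functions $H(\cdot,\xi)$ with $\xi$ finite are the characters of $\mathbb T^S$, so they span a dense subspace of $C(\mathbb T^S)$. Thus $K_\varepsilon^{\lfloor t/\varepsilon\rfloor}$ converges strongly to a Markov operator $T_t$ with $T_tH(\cdot,\xi)=\mathbf E_\xi[H(\cdot,\xi_t)]$. On characters, the semigroup property and strong continuity of $(T_t)$ follow from the Markov property and right continuity of the finite particle system. So $(T_t)$ is a Feller semigroup.

By [11], Theorem 4.2.6, the step processes $Z^\varepsilon_{\lfloor t/\varepsilon\rfloor\varepsilon}$ converge to the associated process $Z$. They differ from $Z^\varepsilon_t$ by at most $2\varepsilon$ in each coordinate, which proves (a). The law at each fixed time converges as well.

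For finite $\xi$, integrating $T_tH(\cdot,\xi)$ against $\mathbf Q(z,\cdot)$ and using (2.1) gives (1.3). The bound (3.1) passes to the limit, so $Z_t\in\mathbb M$ almost surely when $z\in\mathbb M$. For $\xi\in\mathbb L$, restrict $\xi$ to increasing boxes. The left side of (1.3) converges by (1.2) and (2.4), and the right side by dominated convergence. ∎

By Fatou's lemma, (3.3) also holds for $Z$. Averaging (1.3) over a Poisson initial state gives
$$\mathbf E[H(z,\xi_t)]=\mathbf E_z[G(Z_t;a,b)]\qquad\text{if }\xi_0\sim\mathrm{Poi}(a,b). \tag{3.4}$$
The right side of (3.1) is summable in $k$ and does not depend on $\varepsilon$. Hence, for bounded $a$ and $b$,
$$\mathbf E_z[G(Z_t;a,b)]=\lim_{\varepsilon\to0}\mathbf E_z[G(Z^\varepsilon_t;a,b)]. \tag{3.5}$$

### 3.3. A Poisson lower bound

**Proposition 3.2.** *There is a constant $c_0=c_0(\lambda)>0$ such that, for all $t\ge1$ and $\beta:S\to[0,\infty)$,*
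$$\mathbf E\bigl[e^{-\langle\beta,|\xi_t|\rangle}\bigr]\le\exp\Bigl(-\frac{c_0}t\sum_k\bigl(1-e^{-\beta(k)}\bigr)\Bigr).$$

*Proof.* By monotone convergence, we may assume that $\beta$ has finite support. Put $z=e^{-\beta}$. By (3.4) and (3.5), the left side is the limit of $\mathbf E_z[e^{-2\lambda X(Z_t^\varepsilon)}]$ along $\varepsilon=t/N$.

Let $\varepsilon\le1/4$, $\theta_0=\min(2\lambda,1/2)$ and $\theta_{j+1}=\theta_j-4\varepsilon\theta_j^2$. Applying Lemma 2.2(i) and (ii) $N$ times, we get
$$\mathbf E_z\bigl[e^{-2\lambda X(Z_t^\varepsilon)}\bigr]\le\mathbf E_z\bigl[e^{-\theta_NX(Z_0^\varepsilon)}\bigr]\le e^{-(\theta_N-\theta_N^2)X(z)}\le e^{-\theta_NX(z)/2}.$$
The middle step uses Lemma 2.2(ii) once more, with $\Gamma(z)\le2X(z)$. Since $1/\theta_{j+1}\le1/\theta_j+8\varepsilon$, we have $\theta_N\ge(1/\theta_0+8t)^{-1}$. So $c_0=(2/\theta_0+16)^{-1}$ works. ∎

### 3.4. Propagation of Poisson laws

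The lattice version of (1.4) is
$$\partial_ra=\mathcal Aa-2\gamma ab,\qquad\partial_rb=\mathcal Ab-2\gamma ab. \tag{3.6}$$
For bounded nonnegative initial data, it has a unique bounded solution, and $0\le a_r\le\mathcal S_ra_0$, $0\le b_r\le\mathcal S_rb_0$.

**Proposition 3.3.** *Let $d\ge3$ and $K\ge1$. There is a constant $C=C(d,K)$ with the following property. Let $t\ge1$, and let $(a,b)$ solve (3.6) with $0\le a_0,b_0\le K/t$. Then, for all $u\in(0,t]$ and all $z\in\mathbb M$ with $\|1-z\|_1\le Kt$,*
$$\bigl|\mathbf E_z[G(Z_u;a_0,b_0)]-G(z;a_u,b_u)\bigr|\le Ct^{-1/6}.$$

*Proof.* The function $G$ is not harmonic, because $\partial_k\bar\partial_kG=a(k)b(k)G$. We multiply it by a factor close to one that removes this term.

Put $q_r=a_rb_r$, so that $0\le q_r\le Ct^{-2}$. By the mild form of (3.6) and (1.1), the gradients of $a_r$ and $b_r$ are bounded by $Ct^{-1}(1+r)^{-1/2}$ for $r\le t$. Using (3.6) again for the time derivative, we get
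$$\|\nabla q_r\|_\infty+\|\partial_rq_r\|_\infty\le Ct^{-2}(1+r)^{-1/2},\qquad r\le t. \tag{3.7}$$
Let $T=t^{1/3}$ and $g=\int_0^Tp_{2v}(0)\,dv$. Then $0\le1/g-2\gamma\le CT^{-1/2}$. For $y\in\mathbb M$, define
$$V_r(y):=\frac1g\int_0^T\bigl\langle q_r,|\mathcal S_v(1-y)|^2\bigr\rangle\,dv,\qquad F_r(y):=G(y;a_r,b_r)\,e^{-V_r(y)}.$$
We have $|F_r|\le1$ and
$$|F_r(y)-G(y;a_r,b_r)|\le V_r(y)\le CTt^{-2}X(y). \tag{3.8}$$
Take $\varepsilon=u/N\le1$. We follow $\mathbf E_z[F_{u-v}(Z^\varepsilon_v)]$ from $v=0-$ to $v=u$ and treat the two steps of the scheme separately.

*Resampling.* Differentiation gives
$$\partial_k\bar\partial_kF_r=F_r\,\Bigl[\bigl(a_r(k)+\partial_kV_r\bigr)\bigl(b_r(k)+\bar\partial_kV_r\bigr)-\partial_k\bar\partial_kV_r\Bigr].$$
Here $|\partial_kV_r|=|\bar\partial_kV_r|\le CTt^{-2}$ and
$$\partial_k\bar\partial_kV_r=\frac1g\int_0^T\sum_lp_v(l)^2\,q_r(k+l)\,dv.$$
The last expression is a weighted average of $q_r$, since $\sum_lp_v(l)^2=p_{2v}(0)$. Moreover, $\sum_l|l|\,p_v(l)^2\le C$. So the average differs from $q_r(k)$ by at most $CT\|\nabla q_r\|_\infty$. The leading terms cancel, and (3.7) leaves
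$$|\partial_k\bar\partial_kF_r|\le CTt^{-2}(1+r)^{-1/2}.$$
By Lemma 2.2(iii) and (3.2), all resampling steps together change the expectation by at most
$$CTt^{-2}X(z)\Bigl(1+\varepsilon\sum_{j=1}^N(1+u-j\varepsilon)^{-1/2}\Bigr)\le CTt^{-1/2}.$$

*Heat flow.* Write $m_v=1-Z^\varepsilon_v$ and $r=u-v$. Between resampling times, $\partial_vm_v=\mathcal Am_v$. By (3.6) and the symmetry of $\mathcal A$, the derivative in $v$ of the exponent of $F_r(Z_v^\varepsilon)$ is
$$-2\gamma\langle q_r,2\operatorname{Re}m_v\rangle+\frac1g\bigl\langle q_r,|m_v|^2-|\mathcal S_Tm_v|^2\bigr\rangle+\frac1g\int_0^T\bigl\langle\partial_rq_r,|\mathcal S_{v'}m_v|^2\bigr\rangle\,dv'.$$
By (2.3), the first two terms add up to
$$\Bigl(\frac1g-2\gamma\Bigr)\langle q_r,2\operatorname{Re}m_v\rangle-\frac1g\bigl\langle q_r,1-|Z^\varepsilon_v|^2\bigr\rangle-\frac1g\bigl\langle q_r,|\mathcal S_Tm_v|^2\bigr\rangle.$$
Using (3.2), (3.3) with $R=Kt$, and (3.7), the expected modulus of the whole derivative is at most
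$$C\Bigl(\frac{T^{-1/2}+\varepsilon}{t}+(T+v)^{-d/2}+\frac{T}{t\,(1+r)^{1/2}}\Bigr).$$
Its integral over $v\in[0,u]$ is at most $C(T^{-1/2}+\varepsilon+Tt^{-1/2})$.

Adding the two contributions, and using (3.8) at both ends, we obtain
$$\bigl|\mathbf E_z[G(Z_u^\varepsilon;a_0,b_0)]-G(z;a_u,b_u)\bigr|\le C(t^{-1/6}+\varepsilon).$$
Let $N\to\infty$ and apply (3.5). ∎

## 4. The rate equations

### 4.1. Stability

The statements of this subsection hold both on $\mathbb R^d$ and on the lattice. In the lattice case, read $\mathcal S_t$ for $P_t$.

Consider a bounded nonnegative solution of the rate equations on $[r,t]$, and put $s=a+b$ and $w=a-b$. Then $w$ follows the heat flow and $s$ satisfies (1.5). The comparison principle gives
$$|w_t|\le s_t\le P_{t-r}s_r,\qquad s_t\le\frac1{\gamma(t-r)}+\gamma\int_r^tP_{t-v}(w_v^2)\,dv, \tag{4.1}$$
and, for any constant $L>0$,
$$s_r\ge\frac1L\quad\Longrightarrow\quad s_t\ge\frac1{L+\gamma(t-r)}. \tag{4.2}$$

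For a random field $f$, let $\|f\|_*=\sup_x\mathbf E[|f(x)|]$.

**Lemma 4.1.** *Let $(s,w)$ and $(s',w')$ be random fields with uniformly bounded second moments that satisfy (1.5) on $[r,t]$. Suppose that $s_v+s'_v\ge\ell(v)\ge0$ for a deterministic function $\ell$. Then*
$$\|s_t-s'_t\|_*\le e^{-\gamma\int_r^t\ell}\,\|s_r-s'_r\|_*+\gamma\int_r^te^{-\gamma\int_v^t\ell}\,\|w_v^2-w_v'^2\|_*\,dv.$$

*Proof.* The difference $D=s-s'$ is a mild solution of the heat equation with killing rate $U=\gamma(s+s')$ and source $f=\gamma(w^2-w'^2)$. The fields $D$, $U$, $UD$ and $f$ have bounded first moments. Let $B$ be an independent Markov process with the given semigroup. The mild equation says that
$$D_{t-v}(B_v)+\int_0^v(f-UD)_{t-v'}(B_{v'})\,dv'$$
is a martingale in $v$. Integration by parts against $\exp(-\int_0^vU_{t-v'}(B_{v'})\,dv')$ gives the Feynman–Kac formula for $D_t$. In that formula, take absolute values, bound $U$ from below by $\gamma\ell$, and take expectations. ∎

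### 4.2. The solution started from white noise

Let $\operatorname{cut}_L(x)=(x\wedge L)\vee(-L)$. For $\tau\in(0,1]$, let $(a^\tau_t,b^\tau_t)_{t\ge\tau}$ be the bounded solution of (1.4) whose difference $w^\tau$ and sum $s^\tau$ start from
$$w^\tau_\tau=\operatorname{cut}_{\tau^{-3}}(w_\tau),\qquad s^\tau_\tau=|w^\tau_\tau|\vee\frac1{\gamma\tau}. \tag{4.3}$$

*Proof of Proposition 1.1.* For two solutions, Lemma 4.1 applies with $\ell(v)=2/(\gamma v)$. It gives $\|s_t-s_t'\|_*\le(r/t)^2\,C/r$. Letting $r\to0$ proves uniqueness.

For existence, note that $w_\tau(x)$ is normal with standard deviation $\sigma/\tau$. Hence $\|w_t^\tau(x)-w_t(x)\|_{L^8}\le C\tau$ for $t=\tau$, and so for all $t\ge\tau$. By (4.1) and (4.2), we have $s^\tau_t\ge|w^\tau_t|\vee1/(\gamma t)$ and
$$\|s_t^\tau(x)\|_{L^4}\le C(1/t+t\tau^2),\qquad t\ge\tau. \tag{4.4}$$
Here we used the first inequality of (4.1) for $t\le2\tau$, and the second one with $r=t/2$ for $t>2\tau$.

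For $\tau'<\tau\le t$, Lemma 4.1 with $r=\tau$ now gives
$$\|s^\tau_t-s^{\tau'}_t\|_*\le\frac{C\tau}{t^2}+C\int_\tau^t\frac{v^2}{t^2}\,\tau\Bigl(\frac1v+\tau\Bigr)dv\le C\tau\,(t^{-2}+1+t).$$
So $s^\tau_t(x)$ converges in $L^1$ as $\tau\to0$, and also in $L^2$ by (4.4). The convergence is uniform in $x$ and locally uniform in $t$. Taking the upper limit along $\tau=2^{-n}$ yields a jointly measurable version $s$. It satisfies (1.5) and (1.6), and it inherits stationarity and measurability with respect to $W$ from the approximations. ∎

The proof also shows that
$$\|a_1^\tau-a_1\|_*+\|b_1^\tau-b_1\|_*\le C\tau. \tag{4.5}$$

### 4.3. From the lattice to the continuum

**Lemma 4.2.** *Fix $\tau\in(0,1)$. For each $t$, let $(a^t,b^t)$ be a nonnegative solution of (3.6) started at time $\tau t$. Put $\check a^t_r(x)=t\,a^t_{rt}(\lfloor\sqrt t\,x\rfloor)$, and define $\check b^t$ in the same way. Suppose that $(\check a^t_\tau,\check b^t_\tau)$ is uniformly bounded and converges in $L^1_{\mathrm{loc}}$ as $t\to\infty$. Then $(\check a^t_1,\check b^t_1)$ converges locally uniformly to the value at time 1 of the solution of (1.4) started at time $\tau$ from the limiting data.*

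*Proof.* Denote the continuum solution by $(\check a,\check b)$. The rescaled fields satisfy the mild form of (1.4), with the Gaussian kernel replaced by $t^{d/2}p_{rt}(\lfloor\sqrt t\,x\rfloor-\lfloor\sqrt t\,y\rfloor)$. By the local central limit theorem, this kernel converges to the Gaussian one in $L^1(dy)$, locally uniformly in $x$. For $r>\tau$, let
$$e_r(x)=\limsup_{t\to\infty,\ y\to x}\bigl(|\check a^t_r(y)-\check a_r(x)|+|\check b^t_r(y)-\check b_r(x)|\bigr).$$
This function is bounded. The reaction term is Lipschitz on bounded sets. So, by Fatou's lemma, a bound $e_v\le\phi(v)$ for all $v\in(\tau,r)$ implies $e_r\le C\int_\tau^r\phi$. Iterating from a constant $\phi$ gives $e=0$. ∎

## 5. The limit theorem

Throughout this section, $d\ge4$.

### 5.1. Fluctuations

**Lemma 5.1.** *For summable $\beta:S\to\mathbb R$, we have $\operatorname{Var}[\langle\beta,|\xi_t|\rangle]\le2\lambda\|\beta\|_2^2$.*

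*Proof.* By Fatou's lemma, it suffices to treat the initial configuration restricted to a box. Then $Y=\langle\beta,|\xi_t|\rangle$ is a function of finitely many independent variables, one for each site $k$. The variable at $k$ consists of $\xi_0(k)$ and the trajectories and marks attached to $k$.

Let $\xi^k$ and $Y^k$ be obtained by emptying site $k$ at time 0. By the Cauchy–Schwarz inequality and the first part of (1.2),
$$(Y-Y^k)^2\le|\xi_0(k)|\,\langle\beta^2,|\xi_t-\xi^k_t|\rangle.$$
By the second part of (1.2), the right side has expectation at most $\mathbf E[\xi_0(k)^2]\,\mathcal S_t(\beta^2)(k)$, and $\mathbf E[\xi_0(k)^2]\le2\lambda$. The Efron–Stein inequality ([3], Theorem 3.1) states that $\operatorname{Var}[Y]\le\sum_k\mathbf E[(Y-Y^k)^2]$. Summing over $k$ proves the claim. ∎

**Lemma 5.2.** *For $r\ge0$ and $u\ge1$,*
$$\mathbf E\bigl[|\mathcal S_u\xi_r(0)-\mathcal S_{u+r}\xi_0(0)|^2\bigr]\le Cu^{-3}\log(2+r).$$

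*Proof.* For a finite system, $v\mapsto\langle p_{u+r-v},\xi_v\rangle$ is a martingale on $[0,r]$. For $l\sim k$, it jumps by $\pm(p_{u+r-v}(l)-p_{u+r-v}(k))$ at rate $|\xi_v(k)|/(2d)$. Passing to the infinite system and using (1.1), we bound the left side by $Cu^{-d/2-1}\int_0^r\rho(v)\,dv$. Now apply Theorem 0. ∎

### 5.2. Comparison with the rate equations

For $\tau\in(0,1/2]$, start (3.6) at time $\tau t$ from the data with difference and sum
$$\hat w:=\operatorname{cut}_{\tau^{-3}/t}(\mathcal S_{\tau t}\xi_0),\qquad s':=|\hat w|\vee\frac1{\gamma\tau t}. \tag{5.1}$$
Let $(a^{t,\tau},b^{t,\tau})$ be the value of this solution at time $t$.

**Proposition 5.3.** *Let $R\ge1$, and let $z_t\in\mathbb M$ satisfy $\|1-z_t\|_1\le Rt$. For each integer $n\ge4$, there are numbers $\tau=\tau(t)$, taking finitely many values in $[1/n,2/n]$, such that*
$$\limsup_{t\to\infty}\bigl|\mathbf E[H(z_t,\xi_t)]-\mathbf E[G(z_t;a^{t,\tau},b^{t,\tau})]\bigr|\le\frac{CR}n .$$
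*The constant $C$ depends only on $d$ and $\lambda$.*

*Proof.* Constants denoted by $C$ do not depend on $n$, while those denoted by $C_n$ may depend on $n$ and $R$. Write $z=z_t$. The random fields built from $\xi$ below are stationary, so their moments do not depend on the site.

*Step 1. One stretch of free motion.* Let $\delta=n^{-3}$, and divide $[t/n,2t/n]$ into $n^2$ intervals of length $\delta t$. Since $\rho(t/n)\le Cn/t$, one of these intervals, say $[t_0,t_1]$, satisfies
$$\rho(t_0)-\rho(t_1)\le\frac C{nt}.$$
Put $\tau=t_1/t$ and $u=t-t_1$.

Let the particles present at time $t_0$ follow their trajectories without interaction until time $t_1$. Denote the resulting occupation numbers by $\zeta^A\ge\xi_{t_1}^+$ and $\zeta^B\ge\xi^-_{t_1}$, and put $\zeta=\zeta^A-\zeta^B$. Then
$$\mathbf E[|\zeta(0)-\xi_{t_1}(0)|]\le\rho(t_0)-\rho(t_1).$$
By (1.2) and (2.4), restarting the system from $\zeta$ at time $t_1$ changes $\mathbf E[H(z,\xi_t)]$ by at most $CR/n$.

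Let $Z$ be an independent dual process started from $\mathbf Q(z,\cdot)$. By Theorem 1 and Lemma 2.1, the expectation for the restarted system is
$$\mathbf E[H(Z_u,\zeta)]=\mathbf E[H(\mathcal S_{\delta t}Z_u,\xi_{t_0})].$$

*Step 2. Poissonization.* Put $\tilde a=\mathcal S_{\delta t}\xi^+_{t_0}$ and $\tilde b=\mathcal S_{\delta t}\xi^-_{t_0}$. By (2.6), the symmetry of $\mathcal S_{\delta t}$ and (3.3),
$$\bigl|\mathbf E[H(\mathcal S_{\delta t}Z_u,\xi_{t_0})]-\mathbf E[G(Z_u;\tilde a,\tilde b)]\bigr|\le\rho(t_0)\,\mathbf E\bigl[\|\mathcal S_{\delta t}(1-Z_u)\|_2^2\bigr]\le C_nt^{1-d/2}.$$
The right side tends to zero.

*Step 3. Truncation.* Let $\tilde s=\tilde a+\tilde b$ and $\tilde w=\tilde a-\tilde b$. We have $\mathbf E[(\mathcal S_{t_1}\xi_0(0))^2]=2\lambda p_{2t_1}(0)\le C/t_1^2$. We use Lemma 5.2 and the inequality $\mathbf E[(|Y|-L)^+]\le\mathbf E[Y^2]/L$ to get
$$\|\tilde w-\hat w\|_*\le\frac{C\tau}t+o(1/t).$$
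By Lemma 5.1 and Theorem 0, $\mathbf E[\tilde s(0)^2]\le C_n/t^2$. So there is a $K=K(n)$ with $\|(\tilde s-K/t)^+\|_*\le1/(nt)$.

For a lower bound on $\tilde s$, apply Proposition 3.2 at time $t_0$ with $\beta=t^{3/2}p_{\delta t}$. As $d\ge4$, we have $\|\beta\|_\infty\to0$, and thus $1-e^{-\beta}\ge\beta/2$ for large $t$. Markov's inequality gives
$$\mathbf P\Bigl[\tilde s(0)\le\frac{c_0}{4t_0}\Bigr]\le\exp\Bigl(-\frac{c_0t^{3/2}}{4t_0}\Bigr)\longrightarrow0.$$

Now define
$$\hat s:=|\hat w|\vee\frac{c_0}{4t_1}\vee\Bigl(\tilde s\wedge\frac Kt\Bigr),\qquad\hat a:=\frac{\hat s+\hat w}2,\qquad\hat b:=\frac{\hat s-\hat w}2.$$
Since $|\tilde w|\le\tilde s$, we have
$$|\hat s-\tilde s|\le|\hat w-\tilde w|+\Bigl(\frac{c_0}{4t_1}-\tilde s\Bigr)^++\Bigl(\tilde s-\frac Kt\Bigr)^+.$$
The three preceding estimates therefore show that
$$\|\hat a-\tilde a\|_*+\|\hat b-\tilde b\|_*\le\frac C{nt}+o(1/t).$$
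Configurations with laws $\mathrm{Poi}(\tilde a,\tilde b)$ and $\mathrm{Poi}(\hat a,\hat b)$ can be coupled so that their conditional mean distance at each site is at most $|\hat a-\tilde a|+|\hat b-\tilde b|$. By (3.4), (1.2) and (2.4),
$$\bigl|\mathbf E[G(Z_u;\tilde a,\tilde b)]-\mathbf E[G(Z_u;\hat a,\hat b)]\bigr|\le\frac{CR}n+o(1).$$

*Step 4. The rate equations.* Let $(\hat a_r,\hat b_r)_{r\ge t_1}$ solve (3.6), started at time $t_1$ from $(\hat a,\hat b)$. These data lie between $0$ and $C_n/t$. Conditioning on them and applying Proposition 3.3, we get
$$\mathbf E[G(Z_u;\hat a,\hat b)]=\mathbf E[G(z;\hat a_t,\hat b_t)]+o(1).$$

This solution has the same difference field as the one started from (5.1). Denote the two sums by $\hat s_r$ and $s'_r$. By (4.2),
$$\hat s_r\ge\frac1{4t_1/c_0+\gamma(r-t_1)},\qquad s'_r\ge\frac1{\gamma r}.$$
Since $t-t_1\ge t/2$, each of these bounds contributes a factor of at most $C\tau$ to the exponential in Lemma 4.1. Moreover, $\|\hat s\|_*+\|s'\|_*\le C/t_1$. Hence
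$$\|\hat s_t-s'_t\|_*\le C\tau^2\cdot\frac1{\tau t}\le\frac C{nt}.$$
By (2.5), replacing $(\hat a_t,\hat b_t)$ with $(a^{t,\tau},b^{t,\tau})$ changes the expectation of $G(z;\cdot,\cdot)$ by at most $CR/n$. Adding the errors of the four steps completes the proof. ∎

### 5.3. Proof of Theorem 2

Let $f,h:\mathbb R^d\to\mathbb C$ be continuous, with compact support and nonnegative real parts. Put
$$z_t(k)=\exp\bigl(-t^{1-d/2}f(k/\sqrt t)-h(k/t^{1/d})\bigr).$$
Then $\|1-z_t\|_1\le Rt$ for some $R$ and all $t\ge1$, and
$$H(z_t,\xi_t)=\exp\bigl(-\mu_t^+(f)-\mu^-_t(\bar f)-\nu_t^+(h)-\nu^-_t(\bar h)\bigr).$$
For nonnegative random fields $a,b$ on $\mathbb R^d$, define
$$\Psi(a,b):=\mathbf E\Bigl[\exp\Bigl(-\int(af+b\bar f)-a(0)\int(1-e^{-h})-b(0)\int(1-e^{-\bar h})\Bigr)\Bigr].$$

Fix $\tau\in(0,1/2]$ and consider the fields $x\mapsto t\,\mathcal S_{\tau t}\xi_0(\lfloor\sqrt t\,x\rfloor)$. For $d=4$, their finite-dimensional distributions converge to those of $w_\tau$, by the local central limit theorem and Lindeberg's theorem. For $d\ge5$, their variances tend to zero.

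By (1.1), the mean square of the increment between $x$ and $y$ is at most $C_\tau(|x-y|+t^{-1/2})^2$. Approximating by functions that are constant on the cells of a fixed fine grid, we see that the fields converge in law in $L^1_{\mathrm{loc}}$ to $w_\tau$. Thus the rescaled data (5.1) converge in law to the data (4.3).

By Skorohod's representation theorem and Lemma 4.2, the rescaled fields $(a^{t,\tau},b^{t,\tau})$ converge in law, locally uniformly, to the continuous fields $(a_1^\tau,b_1^\tau)$. Since $t^{1/d}=o(\sqrt t)$, Riemann sum approximation gives
$$\mathbf E[G(z_t;a^{t,\tau},b^{t,\tau})]\longrightarrow\Psi(a_1^\tau,b_1^\tau).$$
By (4.5), the limit differs from $\Psi(a_1,b_1)$ by at most $CR\tau$, after enlarging $R$ if necessary. For fixed $n$, Proposition 5.3 involves only finitely many values of $\tau$, all at most $2/n$. Letting $t\to\infty$ and then $n\to\infty$, we conclude that
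$$\mathbf E[H(z_t,\xi_t)]\longrightarrow\Psi(a_1,b_1).$$

By Theorem 0, the four random measures have bounded expected mass on every compact set, so they are tight. The expectations above are joint Laplace transforms of the sums $\mu^++\mu^-$ and $\nu^++\nu^-$ and Fourier transforms of the corresponding differences. They therefore determine the law of any limit point. Since $\Psi(a_1,b_1)$ is the transform of the limit in Theorem 2(b), that part follows.

Finally, take $f\ge0$ with $\int f=1$. The variable $(\mu_t^++\mu^-_t)(f)$ has mean $t\rho(t)(1+o(1))$. By Lemma 5.1, its variance is at most $Ct^{2-d/2}\le C$. These variables are thus uniformly integrable, and (b) implies
$$t\rho(t)\longrightarrow\mathbf E\Bigl[\int s_1f\Bigr]=\mathbf E[s_1(0)].$$
This is (a). ∎
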